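# Uniqueness of KMS states and analyticity of the pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** A translation invariant, finite range quantum spin interaction on $\mathbb Z^D$ has a unique KMS state exactly when the influence of an arbitrary boundary Hamiltonian on a fixed region vanishes as the boundary recedes. Our main result is that, if this happens at a stretched exponential rate (weak mixing), then the pressure is analytic. More precisely, the partition functions on tori have no zeros in a complex neighbourhood of the interaction which does not depend on the volume. Nothing is assumed about the dimension, the temperature, or the commutation of the terms. It follows that weak mixing implies analyticity for classical spin systems in every dimension, and that rapid mixing of a quantum Gibbs sampler implies analyticity.

## 1. Introduction

Exel [E] identified the KMS states of certain gauge actions on the crossed product by a finite index endomorphism with the fixed states of a transfer operator. His theorem requires the conditional expectation to be tracial, and in the commutative case the operator is that of Ruelle [R]. When this operator has a spectral gap, the equilibrium state is unique and the pressure is analytic. These are the two usual meanings of "there is no phase transition". Here we ask whether the first meaning implies the second when there is neither a trace nor a one-dimensional structure.

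We work with a quantum spin system on $\mathbb Z^D$ and a translation invariant, finite range interaction $\Phi$, into which the inverse temperature is absorbed. For a finite set $B$, let $W_B$ be the sum of the terms of $\Phi$ which meet $B$. The *local Gibbs states* in $B$ are those with density proportional to
$$e^{-W_B-L},$$
where $L$ is any self-adjoint local operator supported outside $B$. We call $\Phi$ *weakly mixing* if the dependence of these states on $L$ decays like a stretched exponential in the distance to the boundary (Definition 2.3). Some rate is needed, since the critical planar Ising model has a unique Gibbs state and a singular pressure.

Our first result (Theorem 3.4) says that a functional which nearly satisfies the KMS condition in $B$ is close to a combination of local Gibbs states. It is a quantitative relative of the theorem of Araki and Sewell [AS]. It shows that weak mixing is uniqueness of the KMS state with a rate (Corollary 3.5).

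Our second result (Theorem 4.5) replaces the Markov property of classical Gibbs measures. Under weak mixing, any product of local observables at imaginary times can be exchanged for a scalar plus a very small expression of the same kind on a larger region. The exchange is exact in the presence of arbitrary observables outside that region.

The third result (Theorems 6.5 and 7.1) is the main one. If $\Phi$ is weakly mixing and $\lambda>0$, there is $\delta>0$ such that, on every torus, the Hamiltonian $H$ of $\Phi$ satisfies
$$\operatorname{Tr}\exp\Big(-H-\sum_X\Psi(X)\Big)\ne0
\qquad\text{whenever}\qquad
\sup_x\sum_{X\ni x}e^{\lambda|X|}\|\Psi(X)\|\le\delta .$$
The perturbation need not be self-adjoint, translation invariant, or of finite range. Consequently the pressure is analytic near $\Phi$. Each nearby interaction also has exactly one translation invariant KMS state.

For classical systems, Dobrushin and Shlosman [DS] deduced analyticity from *strong* mixing, which also controls correlations along the boundary. Weak mixing [MO] implies strong mixing on squares when $D=2$ [MOS]. In higher dimensions the boundary layer can have a phase transition of its own [S], so this route is closed. Ott [O] deduced analyticity from weak mixing for the ferromagnetic Ising model. As far as we know, the general implication is new even for classical systems.

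For quantum systems, analyticity is known at high temperature [P], on chains (see [A], and [KK], [X1] for clustering and analyticity at long range), and in perturbative regimes at low temperature (see [X2] for a recent result). Harrow, Mehraban and Soleimanifar [HMS] took up the quantum version of [DS] and derived decay of correlations from the absence of zeros. We know of no earlier general implication from mixing to analyticity for noncommuting interactions when $D\geq2$. The recent papers [RS] and [YK] derive fast mixing of Gibbs samplers from strong spatial conditions.

Several of our tools are borrowed. Combining Lieb–Robinson bounds with analyticity in time is familiar from [HK] and [NS]. Approximate detailed balance on a region, with losses exponential in its volume, appears in [CR] and [BCV]. Section 6 follows the general pattern of multiscale polymer expansions, as in [BY], and ends with the criterion of [KP].

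We finish with two applications, to Gibbs samplers and to the commutative case.

As to notation, $\|\cdot\|$ is the operator norm and $\|\cdot\|_p$ is the Schatten norm for the unnormalized trace. A functional on a matrix algebra is identified with its density. The constants $C$, and the meaning of "large", never depend on the size of the torus or on the sets under consideration.

## 2. Local Gibbs states

**2.1. Standing Hypotheses.**

(i) $A=\bigotimes_{x\in\mathbb Z^D}M_d(\mathbb C)$, and $A_X$ is the subalgebra belonging to a set $X$.

(ii) $\Phi$ assigns a self-adjoint $\Phi(X)\in A_X$ to each finite nonempty $X$. It is translation invariant and vanishes when $\operatorname{diam}X>\ell$.

(iii) $\Lambda=(\mathbb Z/N\mathbb Z)^D$ with $N>4\ell$. We use the same letters for the algebras and the periodic interaction on $\Lambda$, and $H$ is the Hamiltonian of $\Lambda$.

Distances are taken in the maximum norm, and $X^{(r)}$ is the set of sites within distance $r$ of $X$. For finite subsets of either $\mathbb Z^D$ or $\Lambda$ put
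$$H_Z=\sum_{X\subseteq Z}\Phi(X),\qquad W_B=\sum_{X\cap B\ne\emptyset}\Phi(X),\qquad \sigma^Z_z(y)=e^{izH_Z}ye^{-izH_Z}.$$
A KMS state always means a KMS state at inverse temperature $1$ for the dynamics on $A$.

**2.2. Definition.** A *local Gibbs state in $B$* is a state whose density with respect to the trace is proportional to $e^{-W_B-L}$, where $L=L^*$ is supported in a finite set disjoint from $B$. For finite $X\subseteq\mathbb Z^D$, let $\mu(X,w)$ be the supremum of $|\rho(a)-\rho'(a)|$ over all contractions $a\in A_X$ and all local Gibbs states $\rho,\rho'$ in $X^{(w)}$.

**2.3. Definition.** $\Phi$ is *weakly mixing* if there are $\theta\in(0,1]$ and $w_0$ such that
$$\mu(X,w)\le \exp(-w^\theta)$$
for every finite $X$ and every integer $w\ge\max(w_0,|X|^{1/\theta})$.

The customary form of the condition, $\mu(X,w)\le C|X|^Ce^{-w/C}$, implies this one. The definition concerns $\mathbb Z^D$, but it transfers to small subsets of a torus.

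**2.4. Lemma.** *Let $X\subseteq\Lambda$ and $B=X^{(w)}$, and suppose that $|B^{(\ell)}|<N/2$. There is $\tilde X\subseteq\mathbb Z^D$ with $|\tilde X|=|X|$ such that any two local Gibbs states in $B$ differ on $A_X$ by at most $\mu(\tilde X,w)$.*

*Proof.* Each connected component of $B^{(\ell)}$ has fewer than $N/2$ points, so it lifts isometrically to $\mathbb Z^D$. Choose the lifts far apart, and send the remaining sites of $\Lambda$ injectively to other sites. If $\tilde X$ is the image of $X$, then $B$ goes to $\tilde X^{(w)}$ and $W_B$ goes to $W_{\tilde X^{(w)}}$. Hence local Gibbs states go to local Gibbs states. $\square$

We will use two standard locality estimates.

**2.5. Proposition.** *There are $C$ and $v\ge1$ such that, for $y\in A_X$ and $Z=X^{(r)}$,*

(i) *$\|[W_Z-H_Z,\sigma_t^Z(y)]\|\le C|X|^2e^{v|t|-r}\|y\|$ for real $t$,*

(ii) *$\|\sigma^Z_z(y)\|\le Ce^{|X|}\|y\|$ for $|\operatorname{Im}z|\le1/v$.*

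*Proof.* The Lieb–Robinson bound [HK], [NS] gives
$$\|[b,\sigma^Z_t(y)]\|\le C|X|\,\|b\|\,\|y\|\,e^{v|t|-2s}$$
when $b$ is supported at distance $s$ from $X$. For $b=W_Z-H_Z$ we have $s\ge r-\ell$ and $\|b\|\le C|X|(2r+1)^D$. This proves (i).

The $k$-fold commutator of $H_Z$ with $y$ has norm at most $C^kk!\,e^{|X|}\|y\|$, by the proof of [BR: 6.2.4]. Summing the power series, and enlarging $v$ if necessary, proves (ii). $\square$

## 3. Almost KMS functionals

In this section $B\subseteq Y$ are finite subsets of $\mathbb Z^D$ or of $\Lambda$ with $B^{(\ell)}\subseteq Y$, and traces are taken in $A_Y$. Let
$$E(x)=\int uxu^*\,du$$
be the conditional expectation onto $A_{Y\setminus B}$, the integral being over the unitary group of $A_B$. It is also the average over the $d^{2|B|}$ Weyl unitaries, one of which is $1$. This gives the finite index inequality [PP]
$$x\le d^{2|B|}E(x)\qquad(x\ge0).$$

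A faithful state $\psi$ on $A_Y$ is a local Gibbs state precisely when $\log\psi+W_B$ commutes with $A_B$. We need a stable form of this fact.

**3.1. Lemma.** *Let $\psi\in A_Y$ be positive and invertible, with trace $m$. Suppose that*
$$\big\|[\log\psi+W_B,u]\,\psi^{1/2}\big\|_2\le\varepsilon$$
*for all unitaries $u\in A_B$. Then some local Gibbs state $\rho$ in $B$ satisfies $\|\psi-m\rho\|_1^2\le4m^{3/2}d^{|B|}\varepsilon$.*

*Proof.* Consider the function
$$L\mapsto\operatorname{Tr}(\psi L)+m\log\operatorname{Tr}e^{-W_B-L}$$
on the self-adjoint part of $A_{Y\setminus B}$. It is unchanged by adding scalars, and it is coercive modulo scalars because $\psi$ is invertible. Let $\rho$ be the local Gibbs state belonging to a minimizer. The vanishing of the derivative says that $E(m\rho)=E(\psi)$.

Put $\Delta=\log\psi+W_B$ and $V=\Delta-E(\Delta)$. Since $\psi-m\rho$ annihilates $A_{Y\setminus B}$, Pinsker's inequality gives
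$$\|\psi-m\rho\|_1^2\le m\operatorname{Tr}\big((\psi-m\rho)(\log\psi-\log m\rho)\big)=m\operatorname{Tr}\big((\psi-m\rho)V\big).$$
For a unitary $u\in A_B$ we have
$$Vu=\int\big([\Delta,u]-u'^*[\Delta,u'u]\big)\,du',$$
so $\|Vu\psi^{1/2}\|_2\le2\varepsilon$. Squaring and averaging over $u$ yields $\operatorname{Tr}(V^2E(\psi))\le4\varepsilon^2$.

Both $\psi$ and $m\rho$ are at most $d^{2|B|}E(\psi)$. By the Cauchy–Schwarz inequality, $|\operatorname{Tr}(\psi V)|$ and $|\operatorname{Tr}(m\rho V)|$ are therefore at most $2m^{1/2}d^{|B|}\varepsilon$. $\square$

Now let $R$ be large and suppose that
$$|B|\le R^{1/5},\qquad |Y|\le R^{D+1},\qquad Z:=B^{(\lfloor R/2\rfloor)}\subseteq Y.$$
Write $\sigma=\sigma^Z$, $T=R^{1/2}$ and $\Omega=R^{1/4}$. For a unitary $u\in A_B$ define
$$\tilde u=\int_{\mathbb R}g(s)\sigma_s(u)\,ds,\qquad g(z)=e^{-z^2}\,\frac{\sin\Omega z}{\pi z}.$$
Then $\sigma_z(\tilde u)=\int g(s-z)\sigma_s(u)\,ds$. Moreover $|g(z)|\le\Omega e^{\Omega}e^{-(\operatorname{Re}z)^2}$ for $|\operatorname{Im}z|\le1$.

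Move the contour defining $\tilde u$ to $\operatorname{Im}z=-1/v$. Then split the sine into exponentials and move the term containing $e^{i\Omega z}$ to $\operatorname{Im}z=1/v$. The residue is $u$, and by (2.5.ii) the two remaining integrals have norm at most $Ce^{|B|-\Omega/v}$. Thus, for large $R$,
$$\|\tilde u-u\|\le e^{-\Omega/2v},\qquad \|\sigma_z(\tilde u)\|\le e^{2\Omega}\quad(|\operatorname{Im}z|\le1).\tag{3.2}$$

**3.3. Definition.** A self-adjoint $\phi\in A_Y$ with $\|\phi\|_1\le1$ is *almost KMS* if
$$\|\sigma_t(\tilde u)\phi-\phi\,\sigma_{t-i}(\tilde u)\|_1\le e^{-T}$$
for all unitaries $u\in A_B$ and all $t\in[-T,T]$.

We do not require positivity, because $\phi$ will later come from the Hahn–Banach theorem.

**3.4. Theorem.** *Let $R$ be large and let $\phi$ be almost KMS. There are local Gibbs states $\rho_1,\rho_2$ in $B$ and numbers $c_1,c_2\in[0,6]$ such that*
$$\|\phi-c_1\rho_1+c_2\rho_2\|_1\le\exp(-R^{1/5}).$$
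*If $\phi\ge0$ one may take $c_2=0$.*

*Proof.* Replace each eigenvalue of $\phi$ of modulus less than $e^{-T}d^{-|Y|}$ by that number. This moves $\phi$ by at most $2e^{-T}$ in trace norm. Afterwards $\|\phi\|_1\le2$, and the inequality in (3.3) holds with right hand side $Ce^{2\Omega-T}$. We can now write
$$\phi=Se^{-h},$$
where $S$ is a self-adjoint unitary commuting with $h=h^*$, and $\|h\|\le R^{D+2}$.

Fix a unitary $u\in A_B$ and consider the entire function
$$f(z)=e^{-izh}\sigma_z(\tilde u)e^{izh}\phi .$$
For $z=t-is$ with $0\le s\le1$, it equals $|\phi|^s\sigma_z(\tilde u)|\phi|^{1-s}$ up to unitary factors on the left and right. Hölder's inequality gives $\|f\|_1\le2e^{2\Omega}$ on this strip. Differentiation only introduces commutators with $h$ and $H_Z$ in the middle factor, so $\|f'\|_1,\|f''\|_1\le e^{3\Omega}$ there. A direct computation gives
$$f(t)-Sf(t-i)S=e^{-ith}\big(\sigma_t(\tilde u)\phi-\phi\,\sigma_{t-i}(\tilde u)\big)e^{ith}.$$
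Hence the functions $f_\pm=(f\pm SfS)/2$ satisfy
$$\|f_\pm(t)\mp f_\pm(t-i)\|_1\le Ce^{2\Omega-T}\qquad(|t|\le T).$$

Let $s=e^{-T/3}$ and $z_0=-is$. By the residue theorem, $f_+'(z_0)$, $f_-(z_0)$ and $f_-'(z_0)$ are the integrals of $f_+$, $f_-$ and $f_-$ over the boundary of the strip against $1/2\pi i$ times
$$\frac{\pi^2}{\sinh^2\pi(z-z_0)},\qquad\frac{\pi}{\sinh\pi(z-z_0)},\qquad\frac{\pi^2\cosh\pi(z-z_0)}{\sinh^2\pi(z-z_0)},$$
respectively. Under $z\mapsto z-i$ the first kernel is periodic and the other two change sign. On the real axis all three are bounded by $Cs^{-2}e^{-\pi|t|}$. The contributions of the two boundary lines therefore cancel up to $Cs^{-2}e^{2\Omega-T}$.

Passing from $z_0$ to $0$ costs at most $se^{3\Omega}$. So $f'(0)$ and $f_-(0)$ have trace norm at most $Ce^{3\Omega-T/3}\le e^{-\Omega}$. Now
$$f'(0)=i[H_Z-h,\tilde u]\phi,\qquad 2f_-(0)=S[S,\tilde u]\phi,\qquad [H_Z,u]=[W_B,u].$$
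Using (3.2) we conclude that
$$\|[W_B-h,u]\phi\|_1\le e^{-\Omega/3v},\qquad\|[S,u]\phi\|_1\le e^{-\Omega/3v}.$$

Write $\phi=\psi_1-\psi_2$, where $\psi_1=(2+S)e^{-h}$ and $\psi_2=2e^{-h}$. If $\psi$ is either of these, then $\Delta=\log\psi+W_B$ is $W_B-h$ plus a fixed combination of $S$ and $1$. Also $\psi=\phi k$ with $\|k\|\le3$. Hence
$$\|[\Delta,u]\psi^{1/2}\|_2^2\le\|[\Delta,u]\|\,\|[\Delta,u]\psi\|_1\le e^{-\Omega/4v}.$$
Lemma 3.1 applies to $\psi_1$ and $\psi_2$, whose traces are at most $6$. Since $|B|\le R^{1/5}$ while $\Omega=R^{1/4}$, the result follows. If $\phi\ge0$, apply the lemma to $\psi=\phi$ instead. $\square$

**3.5. Corollary.** *$\Phi$ has a unique KMS state if and only if $\mu(X,w)\to0$ as $w\to\infty$, for every finite $X$.*

*Proof.* A local Gibbs state in $B$ satisfies the energy–entropy inequality of [BR: 5.3.15] for every $y\in A_B$, with the derivation $i[W_B,y]$. Hence every limit of such states as $B$ increases to $\mathbb Z^D$ is KMS. So uniqueness implies $\mu(X,w)\to0$.

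Conversely, let $\omega$ be KMS and fix $B=X^{(w)}$. Take $Y=Z$, and let $\phi$ be the density of $\omega$ on $A_Y$. The relation in (3.3) is an exact identity for $\omega$ if the infinite volume dynamics is used throughout. By (2.5.i), replacing that dynamics by $\sigma^Z$ costs less than $e^{-T}$ for large $R$. Applying (3.4) and letting $R\to\infty$, we see that $\omega|_{A_X}$ is a limit of restrictions of local Gibbs states in $B$. Thus two KMS states differ on $A_X$ by at most $\mu(X,w)$. $\square$

## 4. Insertions

We now work on the torus $\Lambda$.

**4.1. Definition.** A *monomial* supported in $X$, with $k$ *slices*, is a list
$$m=\big(y_0;(y_1,\tau_1),\dots,(y_k,\tau_k)\big),\qquad0\le\tau_1\le\dots\le\tau_k\le1,$$
in which the $y_i$ are contractions in $A_X$. Its value is
$$\langle m\rangle=\frac{\operatorname{Tr}\big(y_0e^{-\tau_1H}y_1e^{-(\tau_2-\tau_1)H}\cdots y_ke^{-(1-\tau_k)H}\big)}{\operatorname{Tr}e^{-H}}.$$
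An *insertion* $K\in\mathcal I(X,n)$ is a complex Borel measure on the compact space of monomials supported in $X$ with at most $n$ slices. We write $\|K\|$ for its total variation and put $\langle K\rangle=\int\langle m\rangle\,dK(m)$.

Hölder's inequality gives $|\langle K\rangle|\le\|K\|$. A list whose entries are not contractions is read as a multiple of a monomial. In particular $a\in A_X$ is an insertion of norm $\|a\|$ with no slices.

Monomials with disjoint supports are multiplied by multiplying their entries $y_0$ and listing all slices in order of time. The way ties are broken never affects a value, since the entries concerned commute. This extends to insertions with disjoint supports. Numbers of slices add, and $\|KJ\|\le\|K\|\|J\|$.

Fix $Y\subseteq\Lambda$. For insertions supported in $Y$ we write $K\equiv K'$ if
$$\langle KJ\rangle=\langle K'J\rangle$$
for every insertion $J$ supported in $\Lambda\setminus Y$, with any number of slices. Consecutive slices at the same time can be merged without changing the class of a monomial. A first slice $(y,0)$ can be absorbed by replacing $y_0$ with $y_0y$. A last slice $(y,1)$ can be absorbed by replacing $y_0$ with $yy_0$.

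**4.2. Lemma.** *Let $m$ be a monomial supported in $Y$ with at most $n$ slices, and let $(y,\tau)$ be one of them, with $y\in A_X$. Let $\tau_-$ and $\tau_+$ be the times of the neighbouring slices, or $0$ and $1$ where there is none. Suppose that $\tau_-<\tau_+$, $Z=X^{(r)}$, $Z^{(\ell)}\subseteq Y$ and $T\ge1$. For $z=t+i\tau'$ in the rectangle*
$$Q=[-T,T]+i[\tau_-,\tau_+],$$
*let $m_z$ be obtained by replacing $(y,\tau)$ with $(\sigma^Z_t(y),\tau')$. Then there are $U_z\in\mathcal I(Y,n)$, continuous in $z$, with*
$$\|U_z\|\le CT|X|^2e^{vT-r},$$
*such that, for every $J$ supported outside $Y$, the function $z\mapsto\langle(m_z-U_z)J\rangle$ is continuous on $Q$ and holomorphic inside.*

*Proof.* It suffices to consider a monomial $J$. The function $G(z)=\langle m_zJ\rangle$ is smooth except where $\tau'$ crosses a time of $J$. It is continuous there, because $\sigma^Z_t(y)$ commutes with the entries of $J$. So $G$ is Lipschitz.

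Differentiation in $t$ replaces $\sigma_t^Z(y)$ by $i[H_Z,\sigma^Z_t(y)]$. Differentiation in $\tau'$ replaces it by $-[H,\sigma^Z_t(y)]=-[W_Z,\sigma^Z_t(y)]$. Therefore $\bar\partial G(z)=\langle F_zJ\rangle$, where $F_z$ is $m_z$ with this entry replaced by
$$-\tfrac i2\,[W_Z-H_Z,\sigma^Z_t(y)]\in A_Y.$$
Note that $F_z$ does not depend on $J$. Set
$$U_z=\frac1\pi\int_Q\frac{F_\zeta}{z-\zeta}\,d^2\zeta .$$
Then $\bar\partial\langle(m_z-U_z)J\rangle=0$ inside $Q$ in the sense of distributions. The norm bound follows from (2.5.i). $\square$

The first use of this lemma is to remove all slices.

**4.3. Proposition.** *Let $T\ge1$, $r=\lceil(v+1)T\rceil$ and $X_1=X^{(nr)}$, and suppose that $X_1^{(\ell)}\subseteq Y$. Every $K\in\mathcal I(X,n)$ satisfies $K\equiv a+K_1$, where $a\in A_{X_1}$, $K_1\in\mathcal I(Y,n)$, and*
$$\|a\|\le\|K\|,\qquad\|K_1\|\le CnT|X_1|^2e^{-T}\|K\|.$$

*Proof.* Consider the first slice $(y,\tau)$ of a monomial $m$. If $\tau$ equals $\tau_-$ or $\tau_+$, merge or absorb it. Otherwise apply (4.2), and let $\pi$ be the harmonic measure on $\partial Q$ seen from $i\tau$. Then
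$$m\equiv\int_{\partial Q}m_z\,d\pi(z)+U_{i\tau}-\int_{\partial Q}U_z\,d\pi(z).$$
Since $Q$ has height at most $1$, its vertical sides have harmonic measure at most $Ce^{-T}$. On the horizontal sides $m_z$ is equivalent to a monomial with one slice fewer, whose support has grown by at most $r$.

We have thus removed one slice without increasing the norm, at the cost of a remainder of norm at most $CT|X_1|^2e^{-T}$. Integrate over $m$ and repeat $n$ times. What is left is a measure on monomials without slices, and this is equivalent to its barycentre $a$. $\square$

The second use concerns the seminorm on $A_Y$ given by
$$[x]=\inf\{\|K\|:K\in\mathcal I(Y,1),\ K\equiv x\}\le\|x\|.$$

**4.4. Proposition.** *Let $R,B,Z,Y$ be as in (3.3), with $R$ large and $Z^{(\ell)}\subseteq Y$. If $\phi\in A_Y$ satisfies $|\operatorname{Tr}(\phi x)|\le[x]$ for all $x\in A_Y$, then the real and imaginary parts of $\phi$ are almost KMS.*

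*Proof.* Clearly $\|\phi\|_1\le1$. Let $x\in A_Y$ be a contraction and $u\in A_B$ a unitary. Apply (4.2) to the monomial $(x;(u,\tau))$ on the rectangle $Q=[-2T,2T]+i[0,1]$, where $T=R^{1/2}$. For real $s$ we have $m_s\equiv x\sigma_s(u)$ and $m_{s+i}\equiv\sigma_s(u)x$.

Let $\zeta$ be $t$ or $t+i$, with $|t|\le T$. Cauchy's theorem gives
$$\oint_{\partial Q}g(z-\zeta)(m_z-U_z)\,dz\equiv0.$$
The terms $m_z$ on the horizontal sides, extended to full lines, give $x\sigma_\zeta(\tilde u)-\sigma_{\zeta-i}(\tilde u)x$. The added tails and the vertical sides have norm at most $Ce^{2\Omega-T^2}$. The terms $U_z$ contribute at most $Ce^{2\Omega}T|B|^2e^{2vT-R/2}$. So for large $R$,
$$\big[\,x\sigma_\zeta(\tilde u)-\sigma_{\zeta-i}(\tilde u)x\,\big]\le e^{-T}.$$
Pairing with $\phi$ and taking the supremum over $x$, we obtain
$$\|\sigma_\zeta(\tilde u)\phi-\phi\,\sigma_{\zeta-i}(\tilde u)\|_1\le e^{-T}.$$
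The case $\zeta=t$ is the inequality of (3.3) for $\phi$. The adjoint of the case $\zeta=t+i$, with $u^*$ in place of $u$, is the same inequality for $\phi^*$. $\square$

We can now prove the substitute for the Markov property.

**4.5. Theorem.** *Suppose that $\Phi$ is weakly mixing. There are $\vartheta\in(0,1)$ and $R_0$, independent of $N$, with the following property. Let $R\ge R_0$ be an integer, and let $K\in\mathcal I(X,n)$ with $1\le|X|\le R^\vartheta$ and $1\le n\le R^\vartheta$. Then there are $c\in\mathbb C$ and $K'\in\mathcal I(X^{(R)},n)$ with*
$$|c|\le\|K\|,\qquad\|K'\|\le\exp(-R^\vartheta)\|K\|,$$
*such that, for every insertion $J$ supported outside $X^{(R)}$,*
$$\langle KJ\rangle=c\,\langle J\rangle+\langle K'J\rangle .$$

*Proof.* Put $Y=X^{(R)}$ and assume $\|K\|=1$. If $R\ge N$ then $Y=\Lambda$, and we take $c=\langle K\rangle$ and $K'=0$. So suppose that $R<N$, and let
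$$\vartheta=\frac{\theta}{6(3D+2)(D+1)}.$$

Apply (4.3) with $T=R^{2\vartheta}$. For large $R$ it gives $K\equiv a+K_1$, where $a\in A_{X_1}$ is a contraction and
$$|X_1|\le R^{(3D+2)\vartheta},\qquad\|K_1\|\le\tfrac12\exp(-R^\vartheta).$$
Let $w=\lceil R^{(3D+2)\vartheta/\theta}\rceil$ and $B=X_1^{(w)}$. Then $|B^{(\ell)}|\le CR^{1/6}$, $B\subseteq X^{(R/4)}$ and $|Y|\le R^{D+1}$. So (2.4), (3.4) and (4.4) all apply.

Let $c$ be the value at $a$ of some local Gibbs state in $B$. Since $w\ge|X_1|^{1/\theta}$, weak mixing shows that every local Gibbs state $\rho$ in $B$ satisfies
$$|\rho(a-c)|\le\exp(-w^\theta)\le\exp(-R^{2\vartheta}).$$

By the Hahn–Banach theorem there is $\phi\in A_Y$ with $|\operatorname{Tr}(\phi x)|\le[x]$ for all $x$, and with $\operatorname{Tr}(\phi(a-c))=[a-c]$. Applying (4.4), and then (3.4) to the real and imaginary parts of $\phi$, we find
$$[a-c]\le24\exp(-R^{2\vartheta})+4\exp(-R^{1/5})<\tfrac12\exp(-R^\vartheta).$$
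Hence $a\equiv c+K_2$ for some $K_2\in\mathcal I(Y,1)$ of norm at most $\frac12\exp(-R^\vartheta)$. Take $K'=K_1+K_2$. $\square$

We do not claim that $K'$ depends linearly on $K$, and this will not be needed.

## 5. Two counting lemmas

Both lemmas are standard. The second is a form of the criterion of [KP], with the inductive proof of [D]. Let $P$ be a countable set with a reflexive and symmetric relation $\sim$. For a finite multiset $\mathbf m$ in $P$, write $\mathbf m!$ for the product of the factorials of its multiplicities.

**5.1. Lemma.** *Let $\nu,a:P\to[0,\infty)$ satisfy $\sum_{q\sim p}\nu(q)e^{a(q)}\le a(p)$ for all $p$. Then*
$$\sum_{\mathbf m\ni p}\frac1{\mathbf m!}\prod_{q\in\mathbf m}\nu(q)\le\nu(p)e^{a(p)},$$
*where the sum is over the finite multisets which contain $p$ and are connected under $\sim$.*

*Proof.* Put $t_0=1$ and $t_{k+1}(p)=\exp\big(\sum_{q\sim p}\nu(q)t_k(q)\big)$. By induction $t_k\le e^a$. Expanding the exponentials shows that $t_k(p)$ is the sum of $\nu(q_1)\cdots\nu(q_n)/n!$ over all $n$, all $q_1,\dots,q_n$, and all trees on $\{0,\dots,n\}$ of depth at most $k$ from the root $0$ whose edges join related elements, where $q_0=p$. Every connected multiset has a spanning tree. So the sum in the statement is at most $\nu(p)\sup_kt_k(p)$. $\square$

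**5.2. Lemma.** *Let $c:P\to\mathbb C$ and $a:P\to[0,\infty)$, and put $x=|c|e^a$. Suppose that $x$ is summable, $x\le\frac12$, and $2\sum_{q\sim p}x(q)\le a(p)$ for all $p$. Then*
$$\Xi(P):=\sum_I\prod_{p\in I}c(p)\ne0,$$
*where $I$ runs over the finite subsets of $P$ with no two distinct members related.*

*Proof.* We show by induction on the finite set $F\subseteq P$ that $\Xi(F)\ne0$ and
$$|\Xi(F)/\Xi(F\setminus\{p\})-1|\le x(p)\qquad(p\in F).$$
Let $F_p$ consist of the members of $F$ not related to $p$. Then $\Xi(F)=\Xi(F\setminus\{p\})+c(p)\Xi(F_p)$. Removing the neighbours of $p$ one at a time, the induction hypothesis gives
$$|\Xi(F_p)/\Xi(F\setminus\{p\})|\le\prod_{q\sim p}(1-x(q))^{-1}\le e^{a(p)}.$$
This proves the claim. It follows that $|\Xi(F)|\ge\exp(-2\sum_Px)$. The series for $\Xi(P)$ converges absolutely, so the same bound holds for $P$. $\square$

## 6. Zeros of the partition function

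In this section $\Phi$ is weakly mixing and $\lambda>0$ is fixed. With $\vartheta$ as in (4.5), put $b=2(D+1)/\vartheta$. Choose an integer $M\ge2b/\vartheta$ and let
$$R_j=2^{Mj}.$$
Fix an integer $j_0$ so large that $R_{j_0}\ge R_0$ and that the estimates below, stated for large $j$, hold for all $j\ge j_0$. It depends only on $\Phi$ and $\lambda$. Put
$$\delta=\min\big(\lambda/2,\ \exp(-\lambda2^{j_0}/2)\big).$$

Let $\Psi(X)\in A_X$, for $\emptyset\ne X\subseteq\Lambda$, be arbitrary operators with
$$\|\Psi\|_\lambda:=\sup_x\sum_{X\ni x}e^{\lambda|X|}\|\Psi(X)\|\le\delta .$$
Our aim is to show that
$$\Xi=\operatorname{Tr}e^{-H-\sum_X\Psi(X)}\big/\operatorname{Tr}e^{-H}$$
is not zero.

We will construct countable sets $\mathcal C_j$, for $j\ge j_0$, whose members are called *clusters of level $j$*. Each cluster $\gamma$ has a support $X(\gamma)$, a slice number $n(\gamma)$, a *size* $s(\gamma)$, and an insertion $K(\gamma)\in\mathcal I(X(\gamma),n(\gamma))$.

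A cluster of level $j_0$ is a nonempty finite multiset $\gamma=\{X_1,\dots,X_k\}$ of nonempty subsets of $\Lambda$ which is connected under overlap. We put
$$X(\gamma)=\bigcup X_i,\qquad n(\gamma)=k,\qquad s(\gamma)=2^{j_0}+\sum|X_i|.$$
The insertion $K(\gamma)$ is $(-1)^k/\gamma!$ times the integral, over $\tau\in[0,1]^k$, of the list with $y_0=1$ and with the slices $(\Psi(X_i),\tau_i)$ in order of time. The Duhamel series, grouped into connected components, reads
$$\Xi=\sum_{\mathbf g}\Big\langle\prod_{\gamma\in\mathbf g}K(\gamma)\Big\rangle,\tag{$\dagger$}$$
where $\mathbf g$ runs over the subsets of $\mathcal C_{j_0}$ with pairwise disjoint supports.

A cluster of level $j+1$ will be a finite set of clusters of level $j$. So a cluster has *parts* at each level from $j_0$ up to its own: itself, its members, their members, and so on.

**6.1. Definition.** Suppose that the clusters of level at most $j$ have been constructed.

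(i) $\gamma\in\mathcal C_j$ is *small* if $s(\gamma)<2^{j+1}$.

(ii) $\gamma,\gamma'\in\mathcal C_j$ are *close* if their supports are within distance $2R_j$.

(iii) Two clusters *collide at level $i$* if they have parts of level $i$ which are close.

(iv) A set of clusters of level at most $j$ is *$j$-admissible* if no two distinct members collide at a level below $j$, and its members of level $j$ have disjoint supports.

(v) $\mathcal C_{j+1}$ consists of the nonempty $j$-admissible subsets $\Gamma$ of $\mathcal C_j$ which are connected under closeness.

If $\Gamma=\{\gamma\}$ with $\gamma$ small, we call $\Gamma$ *screened*. In this case apply (4.5) to $K(\gamma)$ with $R=R_j$. Denote the resulting scalar by $c(\gamma)$, and put
$$K(\Gamma)=K(\gamma)',\qquad X(\Gamma)=X(\gamma)^{(R_j)},\qquad n(\Gamma)=n(\gamma),\qquad s(\Gamma)=R_j^{\vartheta/2}.$$
For every other $\Gamma$, the insertion is the product of those of its members, the support is the union, and $n$ and $s$ are the sums.

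The next lemma shows that (4.5) does apply. It also explains the large size given to a screened cluster: that cluster is not screened again until its support is tiny compared with the scale.

**6.2. Lemma.** *Every $\gamma\in\mathcal C_j$ satisfies*

(i) *$s(\gamma)\ge2^j$,*

(ii) *$|X(\gamma)|\le s(\gamma)^b$ and $n(\gamma)\le s(\gamma)^b$,*

(iii) *$|X(\gamma)|\le R_j^{D+1}s(\gamma)$,*

(iv) *its parts of any one level are supported in $X(\gamma)$ and have total size at most $s(\gamma)$.*

*Proof.* All four statements are clear at level $j_0$. Suppose that they hold at level $j$. If $\gamma$ is small, then $|X(\gamma)|$ and $n(\gamma)$ are at most $2^{2bj}\le R_j^\vartheta$, as (4.5) requires. The screened cluster $\Gamma=\{\gamma\}$ satisfies
$$s(\Gamma)\ge2^{bj}\ge2^{j+1}>s(\gamma),\qquad|X(\Gamma)|\le R_j^\vartheta(2R_j+1)^D\le R_j^{D+1}=s(\Gamma)^b,$$
and (i)–(iv) follow.

Any other $\Gamma$ has at least two members, or has one member which is not small. This gives (i). The remaining statements are preserved under taking sums. $\square$

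**6.3. Proposition.** *For each $j\ge j_0$ we have the absolutely convergent expansion*
$$\Xi=\sum_{\mathbf d,\mathbf g}\ \prod_{\gamma\in\mathbf d}c(\gamma)\ \Big\langle\prod_{\gamma\in\mathbf g}K(\gamma)\Big\rangle,$$
*where $\mathbf d$ is a set of small clusters of levels below $j$, $\mathbf g\subseteq\mathcal C_j$, and $\mathbf d\cup\mathbf g$ is $j$-admissible.*

*Proof.* For $j=j_0$ this is $(\dagger)$. Take a term at level $j$ and split $\mathbf g$ into components under closeness. The $R_j$-neighbourhoods of the supports of different components are disjoint. We may therefore apply (4.5) successively to all components consisting of one small cluster $\gamma$. Each application gives two terms. In one, $\gamma$ joins $\mathbf d$ with the factor $c(\gamma)$. In the other, it becomes the screened cluster $\{\gamma\}$. Each remaining component becomes a cluster of level $j+1$.

The resulting pairs $(\mathbf d',\mathbf g')$ are $(j+1)$-admissible. Conversely, such a pair arises in exactly one way. Indeed, $\mathbf g$ must be the union of $\mathbf d'\cap\mathcal C_j$ with the members of $\mathbf g'$. The absence of collisions at level $j$ says that the components of this set are the members of $\mathbf g'$ and the singletons from $\mathbf d'\cap\mathcal C_j$.

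Since $|\mathbf g|\le|\Lambda|$, each step multiplies the sum of the products of norms by at most $2^{|\Lambda|}$. This gives absolute convergence. $\square$

**6.4. Proposition.** *For all $j\ge j_0$ and $x\in\Lambda$,*
$$\sum_{\gamma\in\mathcal C_j,\ X(\gamma)\ni x}\|K(\gamma)\|\,e^{\lambda s(\gamma)/4}\le1.$$

*Proof.* Put $\eta_j=2^{-j/2}$, $\kappa_{j_0}=\lambda/2$ and $\kappa_{j+1}=\kappa_j-2\eta_j$. Since $j_0$ is large, $\kappa_j\ge\lambda/4$ for all $j$. We prove the bound with $\kappa_j$ in place of $\lambda/4$.

For $j=j_0$, apply (5.1) to the nonempty subsets of $\Lambda$, related by overlap, with $\nu(X)=e^{\lambda|X|/2}\|\Psi(X)\|$ and $a(X)=\lambda|X|/2$. Its hypothesis holds because $\delta\le\lambda/2$. Summing its conclusion over $X\ni x$ gives the bound $\delta\exp(\lambda2^{j_0}/2)\le1$.

Assume the bound at level $j$. On $\mathcal C_j$ put $\nu=\|K\|e^{\kappa_{j+1}s}$ and $a=\eta_js$. By (6.2.i),
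$$\sum_{X(\gamma)\ni x}\nu(\gamma)e^{a(\gamma)}\le e^{-\eta_j2^j}=\exp(-2^{j/2}).$$
By (6.2.iii), the sum of $\nu e^a$ over the clusters close to a given $\gamma$ is therefore at most
$$s(\gamma)R_j^{D+1}(4R_j+1)^D\exp(-2^{j/2})\le\eta_js(\gamma)$$
for large $j$. So (5.1) applies. It shows that the clusters of level $j+1$ which are not screened contribute at most $\exp(-2^{j/2})\le\frac12$.

A screened cluster $\{\gamma\}$ has $x$ in its support only if $X(\gamma)$ meets the ball of radius $R_j$ about $x$. The screened clusters thus contribute at most
$$(2R_j+1)^D\exp\big(-R_j^\vartheta+\lambda R_j^{\vartheta/2}/2\big)\le\tfrac12.\qquad\square$$

**6.5. Theorem.** *Let $\Phi$ be weakly mixing and let $\lambda>0$. There is $\delta>0$, independent of $N$, such that*
$$\operatorname{Tr}\exp\Big(-H-\sum_{X\subseteq\Lambda}\Psi(X)\Big)\ne0$$
*for every family of operators $\Psi(X)\in A_X$ with $\|\Psi\|_\lambda\le\delta$.*

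*Proof.* Choose $k\ge j_0$ with $2R_k\ge N$, and use (6.3) at level $k+1$. Any two clusters of level $k+1$ collide at level $k$, so $\mathbf g$ has at most one member. Put $c(\gamma)=\langle K(\gamma)\rangle$ for $\gamma\in\mathcal C_{k+1}$.

Let $P$ consist of $\mathcal C_{k+1}$ together with all small clusters of level at most $k$. Write $p\sim q$ if $p$ and $q$ collide at some level $i\le k$. Then $\Xi=\Xi(P)$ in the notation of (5.2), and $|c(p)|\le\|K(p)\|$ for all $p\in P$.

Take $a(p)=\lambda s(p)/8$. By (6.4) and (6.2.i), the sum of $|c|e^a$ over the members of $P$ of level at least $i$ whose support contains a given site is at most
$$\epsilon_i=\sum_{j\ge i}\exp(-\lambda2^j/8).$$
In particular $|c|e^a$ is summable and bounded by $\epsilon_{j_0}\le\frac12$.

Fix $p\in P$. By (6.2.iii–iv), its parts of level $i$ occupy at most $R_i^{D+1}s(p)$ sites. If $q$ collides with $p$ at level $i$, then $q$ has level at least $i$, and its support comes within $2R_i$ of one of those sites. Therefore
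$$\sum_{q\sim p}|c(q)|e^{a(q)}\le s(p)\sum_{i\ge j_0}R_i^{D+1}(4R_i+1)^D\epsilon_i\le\frac{\lambda s(p)}{16},$$
because $j_0$ is large. Lemma 5.2 gives $\Xi\ne0$. $\square$

## 7. The pressure and the KMS states

Let $\mathcal B_\lambda$ be the complex Banach space of translation invariant interactions $\Psi$ on $\mathbb Z^D$, not necessarily self-adjoint, with $\|\Psi\|_\lambda<\infty$. For self-adjoint $\Psi$ the pressure is
$$P(\Psi)=\lim_Q\frac1{|Q|}\log\operatorname{Tr}\exp\Big(-\sum_{X\subseteq Q}\Psi(X)\Big),$$
the limit being taken along cubes. We will use the theorem [BR: 6.2.42] that the translation invariant KMS states of $\Psi$ are exactly the invariant states defining tangent functionals to $P$ at $\Psi$.

**7.1. Theorem.** *Let $\Phi$ be a translation invariant, finite range, weakly mixing quantum spin interaction on $\mathbb Z^D$, and let $\lambda>0$. There is a ball about $\Phi$ in $\mathcal B_\lambda$ such that*

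(i) *the pressure extends to a holomorphic function on this ball,*

(ii) *each self-adjoint interaction in this ball has exactly one translation invariant KMS state, whose value at any local observable depends real analytically on the interaction.*

*In particular $\beta\mapsto P(\beta\Phi)$ is analytic at $\beta=1$.*

*Proof.* Given $\Psi\in\mathcal B_\lambda$, transfer its terms of diameter less than $N/4$ to $\Lambda$, and call their sum $V_N(\Psi)$. This does not increase $\|\Psi\|_\lambda$. By (6.5),
$$p_N(\Psi)=N^{-D}\log\operatorname{Tr}e^{-H-V_N(\Psi)}$$
has a holomorphic branch on the ball $\|\Psi\|_\lambda<\delta$ which is real at self-adjoint $\Psi$. Its real part is bounded above uniformly in $N$, and $p_N(0)$ is bounded. The Borel–Carathéodory inequality, applied on complex lines through $0$, bounds $p_N$ uniformly on the ball of radius $\delta/2$.

For self-adjoint $\Psi$ we have $p_N(\Psi)\to P(\Phi+\Psi)$, since the periodic and free Hamiltonians differ by $o(N^D)$ in norm. For general $\Psi$ in the smaller ball, write $\Psi=\Psi_1+i\Psi_2$ with $\Psi_1,\Psi_2$ self-adjoint. The set of $z$ for which $\Psi_1+z\Psi_2$ lies in that ball is open and convex, and contains $0$ and $i$. Vitali's theorem shows that $p_N(\Psi)$ converges. A bounded pointwise limit of holomorphic functions is holomorphic, which proves (i).

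By (i), the pressure has exactly one tangent functional at each self-adjoint point of the ball. For a local self-adjoint $a$, let $\Psi_a$ be the interaction formed by the translates of $a$. The value of any invariant KMS state at $a$ is minus the derivative of $P$ in the direction $\Psi_a$. This proves (ii). $\square$

**7.2. Remark.** We have not shown that weak mixing persists under perturbation. So (7.1.ii) says nothing about KMS states of the perturbed interaction which are not translation invariant. We also do not know whether a polynomial rate in (2.3) would suffice.

## 8. Gibbs samplers

We now give a dynamical criterion for weak mixing.

**8.1. Definition.** A *Gibbs sampler* for $\Phi$ is a family $(\mathcal L_x)_{x\in\mathbb Z^D}$ of bounded Lindblad generators on $A$ such that, for some $C$,

(i) $\mathcal L_x=\sum_{r\ge0}\mathcal L_{x,r}$, where $\mathcal L_{x,r}$ acts only on the sites within distance $r$ of $x$, annihilates $1$, and has norm at most $Ce^{-r/C}$,

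(ii) $\|\rho\circ\mathcal L_x\|\le Ce^{-\operatorname{dist}(x,B^c)/C}$ for every finite $B$ and every local Gibbs state $\rho$ in $B$.

Put $\mathcal L_Q=\sum_{x\in Q}\mathcal L_x$. The sampler is *rapidly mixing* if, for all $a\in A_X$ and $t\ge0$,
$$\liminf_{Q\uparrow\mathbb Z^D}\operatorname{dist}\big(e^{t\mathcal L_Q}a,\mathbb C1\big)\le C|X|^Ce^{-t/C}\|a\|.$$

The model for this definition is the sampler of [CKG] with Gaussian weights. There $\mathcal L_x$ is a quadratic expression in the real time evolution of operators at $x$. Its kernels decay exponentially and do not depend on the Hamiltonian, and it fixes the Gibbs state of whichever Hamiltonian is used. Conditions (i) and (ii) come from applying (2.5.i) to compare the expressions for $\Phi$, for $H_Z$, and for $W_B+L$. Rapid mixing estimates at high temperature are proved in [RSA].

**8.2. Proposition.** *If $\Phi$ has a rapidly mixing Gibbs sampler, then it is weakly mixing. Hence (6.5) and (7.1) apply.*

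*Proof.* Let $E_y$ be the trace preserving conditional expectation which removes the site $y$, and put $o_y(b)=\|b-E_yb\|$. If a map $\mathcal T$ acts only on a finite set $S$ and annihilates $1$, then it annihilates $A_{S^c}$. Hence $\|\mathcal Tb\|\le\|\mathcal T\|\sum_{z\in S}o_z(b)$.

Apply this to $\mathcal L_{x,r}$ and to $[\mathcal L_{x,r},E_y]$, which vanishes unless $|x-y|\le r$. We obtain, uniformly in $Q$,
$$\|\mathcal L_yb\|+\|[\mathcal L_Q,E_y]b\|\le C\sum_ze^{-|y-z|/C}o_z(b).$$

Let $a\in A_X$ be a contraction and put $a_t=e^{t\mathcal L_Q}a$. The semigroup is contractive, so Duhamel's formula gives
$$o_y(a_t)\le o_y(a)+\int_0^t\|[\mathcal L_Q,E_y]a_s\|\,ds.$$
Iterating these two inequalities yields $\|\mathcal L_ya_t\|\le Ce^{Ct-\operatorname{dist}(y,X)/C}$.

Let $\rho$ be a local Gibbs state in $X^{(w)}$. Then
$$\rho(a_t)-\rho(a)=\int_0^t\sum_{x\in Q}\rho(\mathcal L_xa_s)\,ds.$$
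Use (8.1.ii) for $x\in X^{(w/2)}$, and the preceding bound for the other sites. This gives $|\rho(a_t)-\rho(a)|\le C|X|e^{Ct-w/C}$. Taking $t$ to be a small multiple of $w$ and using rapid mixing, we obtain $\mu(X,w)\le C|X|^Ce^{-w/C}$. $\square$

Thus no Gibbs sampler mixes rapidly at a point where the pressure is singular.

## 9. The commutative case

Suppose finally that every $\Phi(X)$ is diagonal, so that $\Phi$ is a classical interaction with $d$ spin values. Let $\nu_B^\xi$ be its Gibbs distribution in $B$ with boundary configuration $\xi$. Classical weak mixing [MO] asserts that the marginals on any $X\subseteq B$ satisfy
$$\|\nu_B^\xi-\nu_B^{\xi'}\|_X\le C|X|\,e^{-\operatorname{dist}(X,B^c)/C}\tag{$\ddagger$}$$
in total variation, for all finite $B$ and all $\xi,\xi'$.

**9.1. Theorem.** *In every dimension, a translation invariant, finite range classical interaction satisfying $(\ddagger)$ has an analytic pressure. The conclusions of (6.5) and (7.1) hold for classical and quantum perturbations alike.*

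*Proof.* We check (2.3). Let $B=X^{(w)}$ and $B'=X^{(w-\ell)}$. Given $L$ supported outside $B$, write $W_B+L=W_{B'}+L'$. The operator $L'$ is supported outside $B'$ and commutes with every diagonal element of $A_B$, including $W_{B'}$. If $p_\xi$ is the projection onto a configuration $\xi$ of $B\setminus B'$, then
$$e^{-W_B-L}=\sum_\xi e^{-W_{B'}(\,\cdot\,|\xi)}\otimes p_\xi e^{-L'},$$
and each $p_\xi e^{-L'}$ is positive. The restriction of a local Gibbs state to $A_{B'}$ is therefore a convex combination of the diagonal states $\nu_{B'}^\xi$. Now $(\ddagger)$ gives $\mu(X,w)\le C|X|e^{-w/C}$. $\square$

**9.2. Corollary.** *Let $\Phi$ be the nearest neighbour ferromagnetic Potts interaction on $\mathbb Z^D$, with $D\ge2$ and any number of colours, at any $\beta<\beta_c$. Then the pressure is analytic near $\Phi$ in each $\mathcal B_\lambda$. For instance, it is jointly analytic in $\beta$ and in small longitudinal and transverse fields.*

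*Proof.* By [DRT], the wired random-cluster measure in $B$ connects $X$ to the boundary with probability at most $C|X|e^{-\operatorname{dist}(X,B^c)/C}$. The random-cluster measure for a boundary colouring is the wired measure conditioned on a decreasing event, namely that no open path joins different colours.

Couple the measures for two boundary colourings below the wired measure, revealing the wired cluster of the boundary edge by edge. The edges leaving this cluster are closed in all three configurations. So outside it both measures are the same free random-cluster measure, and the spins there can be made to agree. This proves $(\ddagger)$, and (9.1) applies. $\square$

## References

[A] H. Araki, "Gibbs states of a one dimensional quantum lattice", *Comm. Math. Phys.* 14 (1969), 120–157.

[AS] H. Araki and G. L. Sewell, "KMS conditions and local thermodynamical stability of quantum lattice systems", *Comm. Math. Phys.* 52 (1977), 103–109.

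[BCV] T. Bergamaschi, C.-F. Chen and U. Vazirani, "A structural theory of quantum metastability: Markov properties and area laws", preprint, 2025.

[BR] O. Bratteli and D. W. Robinson, "Operator Algebras and Quantum Statistical Mechanics 2", second edition, Springer, 1997.

[BY] D. Brydges and H.-T. Yau, "Grad φ perturbations of massless Gaussian fields", *Comm. Math. Phys.* 129 (1990), 351–392.

[CKG] C.-F. Chen, M. J. Kastoryano and A. Gilyén, "An efficient and exact noncommutative quantum Gibbs sampler", arXiv:2311.09207.

[CR] C.-F. Chen and C. Rouzé, "Quantum Gibbs states are locally Markovian", preprint, 2025.

[D] R. L. Dobrushin, "Estimates of semi-invariants for the Ising model at low temperatures", *Amer. Math. Soc. Transl. Ser. 2* 177 (1996), 59–81.

[DRT] H. Duminil-Copin, A. Raoufi and V. Tassion, "Sharp phase transition for random-cluster and Potts models via decision trees", *Ann. of Math.* 189 (2019), 75–99.

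[DS] R. L. Dobrushin and S. B. Shlosman, "Completely analytical interactions: constructive description", *J. Stat. Phys.* 46 (1987), 983–1014.

[E] R. Exel, "Crossed-products by finite index endomorphisms and KMS states", *J. Funct. Anal.* 199 (2003), 153–188.

[HK] M. B. Hastings and T. Koma, "Spectral gap and exponential decay of correlations", *Comm. Math. Phys.* 265 (2006), 781–804.

[HMS] A. Harrow, S. Mehraban and M. Soleimanifar, "Classical algorithms, correlation decay, and complex zeros of partition functions of quantum many-body systems", arXiv:1910.09071.

[KK] Y. Kimura and T. Kuwahara, "Clustering theorem in 1D long-range interacting systems at arbitrary temperatures", arXiv:2403.11431.

[KP] R. Kotecký and D. Preiss, "Cluster expansion for abstract polymer models", *Comm. Math. Phys.* 103 (1986), 491–498.

[MO] F. Martinelli and E. Olivieri, "Approach to equilibrium of Glauber dynamics in the one phase region I", *Comm. Math. Phys.* 161 (1994), 447–486.

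[MOS] F. Martinelli, E. Olivieri and R. H. Schonmann, "For 2-D lattice spin systems weak mixing implies strong mixing", *Comm. Math. Phys.* 165 (1994), 33–47.

[NS] B. Nachtergaele and R. Sims, "Lieb–Robinson bounds and the exponential clustering theorem", *Comm. Math. Phys.* 265 (2006), 119–130.

[O] S. Ott, "Weak mixing and analyticity of the pressure in the Ising model", *Comm. Math. Phys.* 377 (2020), 675–696.

[P] Y. M. Park, "The cluster expansion for classical and quantum lattice systems", *J. Stat. Phys.* 27 (1982), 553–576.

[PP] M. Pimsner and S. Popa, "Entropy and index for subfactors", *Ann. Sci. École Norm. Sup.* 19 (1986), 57–106.

[R] D. Ruelle, "Statistical mechanics of a one-dimensional lattice gas", *Comm. Math. Phys.* 9 (1968), 267–278.

[RS] C. Rouzé and D. Stilck França, "Rapid mixing of Gibbs samplers via quantum Dobrushin–Shlosman conditions", arXiv:2610.03578.

[RSA] C. Rouzé, D. Stilck França and Á. M. Alhambra, "Optimal quantum algorithm for Gibbs state preparation", preprint, 2024.

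[S] S. B. Shlosman, "Uniqueness and half-space nonuniqueness of Gibbs states in Czech models", *Theoret. and Math. Phys.* 66 (1986), 284–293.

[X1] "Statistical mechanics of one-dimensional long range quantum systems: complex time evolution and transfer operators", arXiv:2612.13803.

[X2] "Provably stable quantum thermal phases of matter", arXiv:2612.17294.

[YK] C. Yin and V. Khemani, "Fast mixing and thermal phases from strong decay of correlations", arXiv:2611.17433.
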